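\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem*{firstthm}{Theorem 1}
\newtheorem*{secondthm}{Theorem 2}
\numberwithin{equation}{section}

\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\widehat{\mathcal{V}}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ot}{\mathbin{\bar\otimes}}

\title[Von Neumann Algebras of Surface Braid Groups]{Endomorphisms of von Neumann Algebras of Surface Braid Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every unital normal endomorphism of the von Neumann algebra of a surface braid group comes from a homeomorphism of the surface, up to a character and an inner automorphism, and that this algebra determines the group among all countable groups. The surface is closed, orientable and of positive genus, and there are at least two strings (three on the torus, where the center is factored out). These bounds are sharp. The results extend the known rigidity theorems for automorphisms, injective endomorphisms and measure equivalences of surface braid groups.
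\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed, connected, orientable surface of positive genus, and let $R$ be the complement of $n$ points of $S$. We write $Mod_R$ for the {\it mapping class group} of $R$, $PMod_R$ for its subgroup fixing every puncture, and $Mod^*_R$ for the {\it extended mapping class group}. Filling in the punctures gives a homomorphism $Mod_R\to Mod_S$. As in \cite{iim}, its kernel is denoted by $Mod_R(S)$, and $PMod_R(S)=Mod_R(S)\cap PMod_R$. In genus at least $2$ these are the $n$-string {\it braid group} and {\it pure braid group} of $S$. On the torus they are the quotients of those groups by their centers \cite{b}.

The {\it von Neumann algebra} $L(\Gamma)$ of a countable group $\Gamma$ is generated by the left translations $u_g$ of $\ell^2\Gamma$. When it is a $\mathrm{II}_1$ factor, $L(\Gamma)^t$ denotes its amplification by $t>0$. An injective homomorphism of groups extends to a homomorphism of their von Neumann algebras, which may then be multiplied by a character and conjugated by a unitary. In general there are many homomorphisms not of this form.

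Irmak, Ivanov and McCarthy \cite{iim} proved that for $n\geq3$ the automorphisms of $PMod_R(S)$, and in genus at least $2$ those of $Mod_R(S)$, are induced by homeomorphisms. See \cite{a}, \cite{c} for other surfaces. Kida and Yamagata extended this to injective homomorphisms between subgroups of finite index, allowing $n=2$ in genus at least $2$ (\cite{ky1}, \cite{ky2}, and \cite{k3} for the torus). Chifan and Kida \cite{ck} proved rigidity under measure equivalence, and $W^*$-superrigidity of the free ergodic probability measure preserving {\it actions} of these groups. The group algebras themselves were shown to be prime in \cite{ckp}. Our two main results determine their endomorphisms and their isomorphisms with other group algebras.

\begin{firstthm}
Let $S$ be a closed connected orientable surface of positive genus. Let $R$ be the complement of $n$ points of $S$, where $n\geq2$, and $n\geq3$ if $S$ is a torus. Let $\Gamma$ and $\Gamma'$ be subgroups of $Mod^*_R$ commensurable with $PMod_R(S)$. Let $\theta:L(\Gamma)\to L(\Gamma')^t$ be a unital normal $*$-homomorphism. Then $t$ is an integer. If $t=1$, then there are a mapping class $m\in Mod^*_R$ with $m\Gamma m^{-1}\subset\Gamma'$, a character $\chi:\Gamma\to\mathbb T$ and a unitary $w\in L(\Gamma')$ such that
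$$\theta(u_g)=\chi(g)\,w\,u_{mgm^{-1}}\,w^*\qquad(g\in\Gamma).$$
In particular, every unital normal endomorphism of $L(\Gamma)$ is an automorphism.
\end{firstthm}

\begin{secondthm}
Let $\Gamma$ be as in Theorem 1. Let $\Lambda$ be any countable group.

(i) If $\Lambda$ is von Neumann equivalent to $\Gamma$, then there is a homomorphism $\Lambda\to Mod^*_R$ with finite kernel and with image commensurable with $PMod_R(S)$.

(ii) If $\theta:L(\Gamma)\to L(\Lambda)^t$ is a $*$-isomorphism, then $t=1$, and $\theta(u_g)=\chi(g)wu_{\delta(g)}w^*$ for an isomorphism $\delta:\Gamma\to\Lambda$, a character $\chi$ and a unitary $w$.
\end{secondthm}

Von Neumann equivalence \cite{ipr} is a common generalization of measure equivalence and of isomorphism of group von Neumann algebras; it is recalled in Section \ref{sec:couplings}.

Suppose that $n=1$ and the genus is at least $2$, or that $n=2$ and $S$ is a torus. Then $\Gamma=PMod_R(S)$ is the fundamental group of $S$ or of a once-punctured torus. It is an HNN extension of a nonabelian free group $\Gamma_0$ with a relation $bcb^{-1}=c'$. For every unitary $v\in L(\langle c\rangle)$, fixing $L(\Gamma_0)$ and sending $u_b$ to $u_bv$ preserves the traces of words, and so defines an automorphism. If it has the form above, then the absolute values of the Fourier coefficients of $w$ are invariant under $h\mapsto gh\delta(g)^{-1}$, $g\in\Gamma_0$. At most one $h$ has a finite orbit, since subgroups of finite index in $\Gamma_0$ have trivial centralizer. So $w$, and then $v$, is a multiple of a group element. Hence both theorems fail, and the bounds on $n$ are sharp.

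We do not treat the sphere or surfaces with boundary. Chifan, Flood and Suzuki \cite{cfs} recently proved the analogue of Theorem 2(ii), with $t=1$, for mapping class groups of closed surfaces of genus at least $3$ and for the central quotients of the classical braid groups on at least $5$ strings. Theirs is the work closest to this paper. Measurable self-embeddings of mapping class groups are studied by Gurieva \cite{gu}.

We follow the strategy of Kida \cite{k2}. From $\theta$ we build projections $p_{c,d}$, indexed by pairs of twist braids and bounding pair braids, which stand for the event that $c$ is sent to $d$. A similar matrix of projections is used in \cite{cfs}. To construct it for a map which need not be onto, we adapt the rank count of \cite{iim}. The remaining difficulty is to show that the $p_{c,d}$ commute. In \cite{cfs} the corresponding difficulty is handled with the Farey graph. Here we use the surface subgroups $\pi_1(R\cup\{x\},x)$: the image of a braid modulo such a subgroup turns out to be recorded by central projections. Once the $p_{c,d}$ commute, a combinatorial theorem of Kida and Yamagata supplies the homeomorphism. Theorem 2 follows by a version of an argument of Furman \cite{f}.

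The paper is organized as follows. Sections \ref{sec:prelim} and \ref{sec:ranks} contain the topology we need, and Sections \ref{sec:couplings} and \ref{sec:free} the analysis. In Sections \ref{sec:supports} and \ref{sec:basic} we construct the projections $p_{c,d}$. In Sections \ref{sec:strings} and \ref{sec:punctures} we show that they respect strings and punctures. In Section \ref{sec:surfsubgp} we prove that they commute. The theorems are proved in Section \ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

From now on $S$, $R$ and $n$ are as in Theorem 1, and $P=PMod_R(S)$. Put $r=n-1$ if $S$ is a torus and $r=n$ otherwise. Thus $r\geq2$.

For a puncture $x$, the kernel $F_x$ of the filling map $ext_x:P\to PMod_{R\cup\{x\}}$ is the free group $\pi_1(R\cup\{x\},x)$ \cite{b}. Filling in the punctures one at a time gives a normal series of $P$ with $r$ factors, each a free group or a hyperbolic surface group. So abelian subgroups of $P$ have rank at most $r$.

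A {\it curve} is an isotopy class of essential nonperipheral circles on $R$. A {\it multicurve} is a possibly empty set of disjoint curves. Curves are {\it parallel} if they are essential and isotopic on $S$. A {\it twist braid} is the Dehn twist about a curve bounding a disc on $S$. A {\it bounding pair braid} is a product of opposite twists about two distinct disjoint parallel curves $\gamma,\gamma'$; we denote it by $\gamma\gamma'$. The disc, or an annulus between $\gamma$ and $\gamma'$, is a {\it carrier} of the braid. The braid has {\it $k$ strings} if it has a carrier with $k$ punctures. (On the torus a bounding pair braid has two carriers.)

We identify such a braid $c$ with the cyclic group it generates, and write $\partial c$ for its set of curves. Let $\W$ be the set of all twist braids and bounding pair braids. Let $\V$ be the subset obtained by omitting the bounding pair braids with separating curves. Two elements $c,c'$ of $\W$ commute exactly when $\partial c\cup\partial c'$ is a multicurve. Otherwise suitable powers of them generate a free group of rank $2$. Indeed, high powers of finitely many twists generate a right-angled Artin group \cite{ko}, in which two noncommuting elements are free \cite{ba}.

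A {\it chain} is a multicurve of pairwise parallel curves. Every chain lies in a {\it full} chain, one with $r+1$ curves, and there are no larger chains. A full chain is ordered linearly, or cyclically on the torus, so that consecutive curves bound once-punctured annuli.

We call $1$-string bounding pair braids and $2$-string twist braids {\it small}. The carrier of a small braid will mean the one which is a pair of pants in $R$. A small braid lies in $F_x$ if $x$ is in its carrier, and has infinite image under $ext_x$ otherwise. Distinct commuting small braids have no puncture in common.

\begin{thm}[\cite{ky2}; \cite{k3} for the torus]
\label{thm:ky}
Let $\phi:\V\to\W$ be a map such that $c$ and $c'$ commute if and only if $\phi(c)$ and $\phi(c')$ commute. Then $\phi$ is induced by an element of $Mod^*_R$.
\end{thm}

Call a Borel action of a countable group $L$ on $X$ {\it amenable} if, for every finite Borel measure on $X$, there are Borel maps $\zeta_k:X\to\mathrm{Prob}(L)$ such that $\|\zeta_k(lx)-l\zeta_k(x)\|_1\to0$ in measure for each $l\in L$. This property passes to products, to subgroups, and to extensions of $L$ with amenable kernel \cite{ar}. Let $\mathcal{EL}(Y)$ be the space of minimal filling laminations of a surface $Y$. It is the boundary of the curve graph, and a minimal filling measured lamination determines its point of $\mathcal{EL}(Y)$ continuously \cite{kl}.

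\begin{thm}[\cite{k1}, \cite{h}]
\label{thm:amenable}
If $Y$ is an orientable surface of finite type and negative Euler characteristic, other than a pair of pants, then $Mod_Y$ acts amenably on $\mathcal{EL}(Y)$.
\end{thm}

Fix a subgroup $G$ of finite index in $P$ which is normal in $Mod^*_R$ and acts trivially on $H_1(R;\mathbb Z/3)$. Since $P$ is finitely generated, every subgroup of finite index contains such a $G$. By \cite[Lemma 2.4]{ck},
\begin{equation}
\label{eq:icc}
\text{every $m\neq1$ in $Mod^*_R$ has infinitely many $G$-conjugates.}
\end{equation}
An infinite normal subgroup of a mapping class group contains a pseudo-Anosov element \cite[Theorem 2.3]{ck}. With (\ref{eq:icc}), this shows that $Mod^*_R$ acts faithfully on $\V$.

Let $G_\sigma$ be the stabilizer in $G$ of a multicurve $\sigma$. Each $g\in G_\sigma$ fixes every curve of $\sigma$ and every component $Y$ of $R-\sigma$, and $g|_Y$ is trivial or of infinite order \cite[Theorem 1.2, Lemma 1.6]{i}. The elements all of whose restrictions are trivial form the group $T_\sigma$ of multitwists about $\sigma$ lying in $G$. It has finite index in the group generated by the $d\in\W$ with $\partial d\subset\sigma$. Its rank is $|\sigma|$ minus the number of parallel classes in $\sigma$. We call $Y$ {\it active} if $g|_Y\neq1$ for some $g\in G_\sigma$.

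\begin{prop}
\label{prop:active}
Let $Y$ be a component of $R-\sigma$.

(i) For $g\in G_\sigma$, the class $g|_Y$ becomes trivial when the punctures of $Y$ and the discs of $S$ bordering on $Y$ are filled in.

(ii) If $Y$ contains a puncture or borders on a disc, and filling in this puncture or disc leaves negative Euler characteristic, then $Y$ is active.

(iii) If $Y$ is active, then $g|_Y$ is pseudo-Anosov for some $g\in G_\sigma$, and some element of $G$ supported in $Y$ has a restriction of infinite order.
\end{prop}

\begin{proof}
Part (i) holds because $g$ is trivial in $Mod_S$. For (ii), push the puncture or disc along a loop and take a power. In (iii), the restrictions form an infinite normal subgroup of $PMod_Y$, which gives $g$. If $t$ is a twist about an interior curve of $Y$, then $gtg^{-1}t^{-1}$ is the second element.
\end{proof}

\section{ranks of supports}
\label{sec:ranks}

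A {\it support} is a pair $s=(\sigma,\Y)$, where $\sigma$ is a multicurve and $\Y$ is a set of components of $R-\sigma$, none of them a pair of pants. A curve {\it avoids} $s$ if it belongs to $\sigma$ or is an interior curve of a component outside $\Y$. The set $D(s)$ of these curves determines $s$. Let
$$L_s=\{g\in G_\sigma: g|_Y=1\text{ for all }Y\notin\Y\}.$$
This group is normal in $G_\sigma$. It is the pointwise stabilizer in $G$ of $D(s)$, and also of a finite subset of $D(s)$.

We call $s$ {\it closed} if the members of $\Y$ are active and every curve fixed by $L_s$ avoids $s$. We write $s\leq s'$ if $\sigma\subset\sigma'$ and $\Y\subset\Y'$. The {\it rank} of $s$ is $|\Y|+\operatorname{rank}T_\sigma$; compare \cite[Proposition 4.1]{iim}. We regard $d\in\W$ as the support $(\partial d,\emptyset)$.

\begin{prop}
\label{prop:rank}
(i) A closed support has rank at most $r$.

(ii) If $s\leq s'$ have the same rank and $s'$ is closed, then $s=s'$.

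(iii) A closed support of rank $1$ either belongs to $\W$ or is $(\partial Y,\{Y\})$ with $T_{\partial Y}=1$. In the second case $Y$ contains a puncture and lies in no carrier of a bounding pair braid.

(iv) If three distinct closed supports of rank $1$ lie below a support of rank $2$, then they are the three bounding pair braids of a chain of three curves.
\end{prop}

\begin{proof}
(i) By Proposition \ref{prop:active}(iii), $G$ has a free abelian subgroup of that rank.

(ii) We have $\Y=\Y'$, and each curve of $\sigma'-\sigma$ is essential on $S$ and parallel to no other curve of $\sigma'$. Let $g\in L_{s'}$, and let $Y\notin\Y$ be a component of $R-\sigma$. Then $g|_Y$ is a multitwist about curves of $\sigma'-\sigma$. These stay distinct, essential and nonperipheral when $Y$ is filled in. So $g|_Y=1$ by Proposition \ref{prop:active}(i). Hence $L_{s'}=L_s$, and $D(s)\subset D(s')\subset D(s)$.

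(iii) The support lies above one of the listed supports, and (ii) applies. If $T_{\partial Y}=1$, the curves of $\partial Y$ are essential on $S$ and pairwise nonparallel. So $Y$ lies in no such carrier, and it has a puncture by Proposition \ref{prop:active}(i).

(iv) By (iii), at most $|\Y|+\#\{d\in\W:\partial d\subset\sigma\}$ closed supports of rank $1$ lie below $(\sigma,\Y)$. In rank $2$ this number exceeds $2$ only if $\Y$ is empty and $\sigma$ contains three parallel curves.
\end{proof}

\section{couplings}
\label{sec:couplings}

Let $\M$ be a von Neumann algebra with separable predual and a faithful normal semifinite trace $\Tr$. A {\it partition} is a family of orthogonal projections with sum $1$. A {\it fundamental domain} for a group action on $\M$ is a projection whose translates form a partition. A {\it coupling from $\Gamma$ to $\Lambda$} is a pair of commuting trace-preserving actions, $\alpha$ of $\Gamma$ and $\beta$ of $\Lambda$, on such an $\M\neq0$, where both actions have fundamental domains and that of $\beta$ has finite trace. If both have finite trace, the coupling is a {\it von Neumann equivalence} \cite{ipr}.

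Let $L$ act with fundamental domains $f$ and $f'$, and let $x$ lie in the fixed algebra $\M^L$. Then
$$\|xf\|_2^2=\sum_l\|l(f')xf\|_2^2=\sum_l\|f'x\,l^{-1}(f)\|_2^2=\|f'x\|_2^2.$$
So $\Tr_L(x)=\Tr(fxf)$ is a faithful normal trace on $\M^L$ which does not depend on $f$. It is preserved by trace-preserving automorphisms commuting with $L$.

Now let $\M$ be a coupling from $G$ to $G$, and let $e$ be a fundamental domain for $\beta$. A family $(x_m)$ indexed by $Mod^*_R$ is {\it equivariant} if $\alpha_g\beta_h(x_m)=x_{hmg^{-1}}$. Our goal is to find an equivariant partition.

\begin{prop}
\label{prop:unique}
Let $(x_m)$ and $(y_m)$ be equivariant families of positive elements, each with sum $1$. Then $x_m=y_m$, and these are projections of trace at most $\Tr(e)$.
\end{prop}

\begin{proof}
We have $\Tr(x_m)=\sum_h\Tr(ex_{hm})\leq\Tr(e)$. So $k\mapsto\Tr(x_my_{mk})$ is summable. Applying $\alpha_g\beta_{mgm^{-1}}$ shows that it is invariant under $G$-conjugation. By (\ref{eq:icc}), $x_my_{mk}=0$ for $k\neq1$. Hence $x_m=x_my_m=y_m$.
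\end{proof}

The crossed product $\M\rtimes(G\times G)$ is again a coupling. An equivariant partition in it lies in $\M$, as we see by comparing it with its conditional expectation. So until Section \ref{sec:main} we assume that $\alpha_g=\operatorname{Ad}u_g$ and $\beta_g=\operatorname{Ad}v_g$ for commuting unitary representations $u,v$ in $\M$.

For $C\subset G$ put $e_C=\sum_{g\in C}\beta_g(e)$. This embeds $\ell^\infty G$ in $\M$. Let $L\subset G$ be a subgroup, acting by $\beta$. As $C$ runs through the finite sets, the projections $e_{LC}\in\M^L$ have finite $\Tr_L$ and increase to $1$. For an abelian subgroup $A\subset G$, acting by $\alpha$, let $z(A,L)$ be the supremum of the projections of $\M^{A\times L}$ with finite $\Tr_L$. This is a form of Popa's intertwining \cite{po}; compare \cite[Lemma 2.3]{cfs}. The projection $z(A,L)$ is central in $\M^{A\times L}$, it decreases as $A$ grows, and
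$$\alpha_g\beta_h(z(A,L))=z(gAg^{-1},hLh^{-1}).$$

Let $\Omega$ be the compact space of ultrafilters on $G$, on which $G$ acts on both sides. Let $O_L$ be the open set of ultrafilters containing a coset $Lg$. Let $C(A)$ be the centralizer of $A$ in $G$. A {\it measure} with values in $\M$ is positive and ultraweakly countably additive. The next argument draws on \cite{o} and on the use of the bidual in \cite{bip}.

\begin{prop}
\label{prop:measure}
There is an $\M$-valued Borel measure $\mu$ on $\Omega$, of total mass $1$, such that:

(a) $\beta_g(\mu(E))=\mu(gE)$;

(b) $\mu(O_L)=z(A,L)$ for every subgroup $L$;

(c) if $E$ is right invariant, then $\mu(E)$ is fixed by $\alpha(C(A))$.
\end{prop}

\begin{proof}
Let $\Psi:\M\to\M$ be a pointwise ultraweak cluster point of the averages of $\alpha$ over a F\o lner sequence of $A$. It is unital and completely positive, and extends to a normal map $\Psi:\M^{**}\to\M$. A Borel set $E$ defines a projection $1_E\in(\ell^\infty G)^{**}\subset\M^{**}$. Put $\mu(E)=\Psi(1_E)$. Then (a) is clear.

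By the mean ergodic theorem, $\Psi(e_{LC})$ is the projection of $e_{LC}$ to the $A$-fixed vectors of $L^2(\M^L)$. Hence $\mu(O_L)=\sup_C\Psi(e_{LC})\leq z(A,L)$. If $p\in\M^{A\times L}$ is a projection of finite trace, then $\Tr_L(p\Psi(e_{LC}))=\Tr_L(pe_{LC})\to\Tr_L(p)$. So $\mu(O_L)p=p$, which proves (b).

The matrix units $v_gev_h^*$ identify $\M$ with $N\ot B(\ell^2G)$, where $N=e\M e$, and identify the fixed algebra $\mathcal N$ of $\beta$ with $N\ot\rho(G)''$, where $\rho$ is right translation. On $\mathcal N$ the map $\Psi$ is a conditional expectation preserving a finite trace, so it is normal there. Let $E$ be right invariant. Then $\Psi(1_Ex)=\Psi(x1_E)$ for $x$ in the algebraic span of the $N\otimes\rho_g$. For a normal state $\varphi$ we have
$$|\varphi\Psi(1_Ex)|^2\leq\varphi\Psi(x^*x),\qquad|\varphi\Psi(x1_E)|^2\leq\varphi\Psi(xx^*).$$
So the equality extends to all $x\in\mathcal N$, by the Kaplansky density theorem. If $h\in C(A)$, then $u_h$ lies in $\mathcal N$ and is fixed by $\alpha(A)$. Therefore $\mu(E)u_h=\Psi(1_Eu_h)=\Psi(u_h1_E)=u_h\mu(E)$.
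\end{proof}

If $\mu(E)$ is a projection, then $\mu(E\cap E')=\mu(E)\mu(E')$ for all $E'$, because $\mu(E\cap E')\leq\mu(E)$ and $\mu(E'-E)\leq1-\mu(E)$.

\begin{cor}
\label{cor:z}
(i) $z(A,L)z(A,L')=z(A,L\cap L')$.

(ii) Let $X$ be a countable $G$-set. Let $x_\xi$, $\xi\in X$, be positive elements fixed by $\alpha(A)$, with $\beta_g(x_\xi)=x_{g\xi}$ and $\sum x_\xi\leq1$. Then $\Tr_{G_\xi}(x_\xi)\leq\Tr(e)$ and $x_\xi\leq z(A,G_\xi)$, and $x_\xi$ commutes with every $z(A,L)$.

(iii) An invariant von Neumann subalgebra of $\M$ which contains a fundamental domain for $\beta$ contains every $z(A,L)$.
\end{cor}

\begin{proof}
Part (i) follows from $O_L\cap O_{L'}=O_{L\cap L'}$. In (ii), we have $\Tr_{G_\xi}(x_\xi)=\sum_{\eta\in G\xi}\Tr(ex_\eta)$, which gives both inequalities. Then $x_\xi z(A,L)=x_\xi z(A,G_\xi\cap L)$, and this is self-adjoint because $x_\xi\in\M^{A\times(G_\xi\cap L)}$. For (iii), use that fundamental domain in the formula $z(A,L)=\sup_C\Psi(e_{LC})$.
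\end{proof}

\section{free subgroups}
\label{sec:free}

This section is the only place in the construction where the fundamental domain of $\alpha$ is used.

\begin{prop}
\label{prop:free}
Let $h_1,h_2\in G$ freely generate a free group $H$. Let $L\subset G$ act amenably on $X$. Let $\nu$ be a measure on $X$ with values fixed by $\alpha(H)$, such that $\beta_l(\nu(E))=\nu(lE)$ for $l\in L$ and $Q=\nu(X)$ is a projection. Then $Qz(\langle h_1\rangle,L)$ and $Qz(\langle h_2\rangle,L)$ are orthogonal.
\end{prop}

\begin{proof}
Represent $\M$ with infinite multiplicity on a separable Hilbert space $\HH$. Let $\mathcal R$ be the $*$-algebra generated by $u(H)$ and $\M'$. It commutes with $\nu$ and with $v(L)$. For a finite sum $T=\sum T_lv_l$ with $T_l\in\mathcal R$, put $\widetilde T=\sum T_l\otimes\lambda_l$ on $\HH\otimes\ell^2L$, where $\lambda$ is left translation. We claim that
\begin{equation}
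\label{eq:min}
\|TQ\|\leq\|\widetilde T\|.
\end{equation}
Let $\mathcal K$ be the Hilbert space spanned by symbols $\psi\otimes\xi$, for bounded Borel functions $\psi$ on $X$ and $\xi\in\HH$, with inner product $\langle\nu(\bar\psi'\psi)\xi,\xi'\rangle$. The algebra $\mathcal R$ acts on the second factor and $L$ acts diagonally. These actions commute. Choose maps $\zeta_k$ for the composition of $\nu$ with a faithful normal state, and define isometries $J_k:Q\HH\to\mathcal K\otimes\ell^2L$ by
$$J_k\xi=\sum_l\big(\zeta_k(\cdot)(l)^{1/2}\otimes\xi\big)\otimes\delta_l.$$
They intertwine $\mathcal R$, and
$$\|(l\otimes\lambda_l)J_k\xi-J_kv_l\xi\|^2\leq\int\|l\zeta_k(l^{-1}x)-\zeta_k(x)\|_1\,d\langle\nu(x)v_l\xi,v_l\xi\rangle\to0.$$
So $\|TQ\|$ is at most the norm of $\sum T_l\,l\otimes\lambda_l$ on $\mathcal K\otimes\ell^2L$. Fell's absorption principle now gives (\ref{eq:min}).

Let $y_{i,k}$ be contractions in the algebra generated by $\M'$ and $v(L)$. The $\widetilde y_{i,k}$ commute with $\M\otimes1$, and they are contractions because $L$ has a fundamental domain in $\M$. For $K\geq1$ put $A_i=K^{-1}\sum_{k=1}^Ku_{h_i}^ky_{i,k}$. Take a fundamental domain for $\alpha(H)$, and let $f$ be the sum of its translates by the reduced words beginning with $h_1^{\pm1}$. The translates of $1-f$ by the powers of $h_1$ are orthogonal, and so are the translates of $f$ by the powers of $h_2$. Hence $\widetilde A_1((1-f)\otimes1)$ and $(f\otimes1)\widetilde A_2$ have norm at most $K^{-1/2}$. By (\ref{eq:min}),
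$$\|A_1A_2Q\|\leq2K^{-1/2}.$$
By the Kaplansky density theorem, this holds for all contractions $y_{i,k}$ in $(\M'\cup v(L))''=(\M^L)'$.

Embed the left module $L^2(\M^L)$ in $\HH$, and let $y_{i,k}$ be right multiplication by $u_{h_i}^{-k}$, extended by zero. Let $p_i\leq Q$ be projections of finite trace in $\M^{\langle h_i\rangle\times L}$. Then
$$\Tr_L(p_1p_2)=\langle A_1A_2p_2,p_1\rangle\leq2K^{-1/2}\|p_1\|_2\|p_2\|_2$$
for every $K$. So $p_1p_2=0$, and the proposition follows.
\end{proof}

\section{supports of abelian subgroups}
\label{sec:supports}

For an abelian subgroup $A$ of $G$ and a support $s$, define the projection
$$Q^A_s=\prod_{\gamma\in D(s)}z(A,G_\gamma)\prod_{\gamma\notin D(s)}(1-z(A,G_\gamma)).$$

\begin{prop}
\label{prop:support}
The $Q^A_s$ form a partition fixed by $\alpha(C(A))$. Suppose that $Q^A_s\neq0$, where $s=(\sigma,\Y)$. Then $Q^A_s\leq z(A,L_s)$, and $s$ is closed. Moreover, there is an $L_s$-equivariant measure on $\prod_{Y\in\Y}\mathcal{EL}(Y)$, of total mass $Q^A_s$, with values fixed by $\alpha(C(A))$.
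\end{prop}

\begin{proof}
Fix a hyperbolic metric of finite area on $R$. For $\omega\in\Omega$ and a curve $\gamma$, let $\ell_\gamma(\omega)$ be the measured lamination $\lim_{g\to\omega}g\gamma/\mathrm{length}(g\gamma)$. It is continuous in $\omega$. Call $\gamma$ {\it stable} if $g\gamma$ is constant on a member of $\omega$. Otherwise the length of $g\gamma$ tends to infinity. Since $i(g\gamma,g\gamma')$ is constant, $\ell_\gamma(\omega)$ then has zero intersection with every $\ell_{\gamma'}(\omega)$.

So the union $\ell(\omega)$ of the geodesic laminations underlying the $\ell_\gamma(\omega)$, for unstable $\gamma$, is a finite disjoint union of minimal laminations. Clearly $\ell(g\omega h)=g\ell(\omega)$. Let $\Y$ be the set of subsurfaces filled by the components of $\ell(\omega)$ which are not curves. Let $\sigma$ consist of their boundary curves and of the remaining components. The curves which do not cross $\ell(\omega)$ are exactly those avoiding $s=(\sigma,\Y)$. This divides $\Omega$ into right invariant Borel sets $\Omega_s$, with $g\Omega_s=\Omega_{gs}$.

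By Proposition \ref{prop:measure} and Corollary \ref{cor:z}(ii), $\mu(\Omega_s)\leq\mu(O_{G_\sigma})$. The latter is a projection, so $\Omega_s-O_{G_\sigma}$ is null. Let $\omega\in\Omega_s\cap O_{G_\sigma}$. We claim that $\omega\in O_{L_s}$. After a right translation, $G_\sigma\in\omega$. An interior curve of a component $Y\notin\Y$ must be stable, since $\ell(\omega)$ has no leaf in the interior of $Y$. So all curves of $D(s)$ are stable, and $\omega$ contains a coset $gL_s=L_sg$ with $g\in G_\sigma$. This proves the claim.

Conversely, if $\omega\in O_{G_\gamma}$, then $\gamma$ is the limit of a stable curve, so it does not cross $\ell(\omega)$. Thus, for almost every $\omega\in\Omega_s$, we have $\omega\in O_{G_\gamma}$ exactly when $\gamma\in D(s)$. It follows that $\mu(\Omega_s)=Q^A_s\leq z(A,L_s)$. If $L_s$ fixes $\gamma$, then $Q^A_s\leq z(A,G_\gamma)$, and so $\gamma\in D(s)$. In particular $L_s$ moves the interior curves of each $Y\in\Y$. Hence $s$ is closed.

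Finally, map $\omega\in\Omega_s\cap O_{G_\sigma}$ to the components of $\ell(\omega)$ in the members of $\Y$. If $G_\sigma g\in\omega$ and $\gamma$ is an interior curve of $Y\in\Y$, the component in $Y$ underlies $\ell_{g^{-1}\gamma}(\omega)$. So this map is Borel. It is right invariant, and the image of $\mu$ is the required measure.
\end{proof}

\begin{prop}
\label{prop:commuting}
Let $A$ and $A'$ be commuting abelian subgroups. Then $Q^A_s$ and $Q^{A'}_{s'}$ commute. If their product is nonzero, then $\sigma\subset D(s')$ and $\sigma'\subset D(s)$. If also $A\subset A'$, then $s\leq s'$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:z}(ii), $Q^A_s$ commutes with all $z(A',G_\gamma)$ and lies below $z(A',G_\sigma)$. This gives the first two assertions. If $A\subset A'$, then also $D(s')\subset D(s)$. So the curves of $\sigma$ lie in $D(s')$ and cross no curve of $D(s')$, whence $\sigma\subset\sigma'$. No interior curve of a member of $\Y$ lies in $D(s')$, whence $\Y\subset\Y'$.
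\end{proof}

\begin{prop}
\label{prop:strict}
Let $\tau$ be a multicurve and $A\subset T_\tau$. Let $c\in\V$ be such that $\tau\cup\partial c$ is a multicurve and some curve of $c$ is interior to an active component $Y$ of $R-\tau$. Then $Q^A_s\,z(c\cap G,L_s)=0$ for all $s$.
\end{prop}

\begin{proof}
Choose $g\in G_\tau$ whose restriction to $Y$ is a high power of a pseudo-Anosov class. Then no two of the braids $c_j=g^jcg^{-j}$ commute, while $g$ and the $c_j$ centralize $A$. Put $z_j=Q^A_sz(c_j\cap G,L_s)=\alpha_g^j(z_0)$.

The kernel of $L_s\to\prod_{Y'\in\Y}Mod_{Y'}$ is abelian. So $L_s$ acts amenably on $\prod\mathcal{EL}(Y')$, by Theorem \ref{thm:amenable}. By Propositions \ref{prop:support} and \ref{prop:free}, the $z_j$ are pairwise orthogonal. They are fixed by $\beta(G_\sigma)$, because $G_\sigma$ normalizes $L_s$, and they all have the same trace $\Tr_{G_\sigma}$. Since $\Tr_{G_\sigma}(Q^A_s)$ is finite, they vanish.
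\end{proof}

\section{basic braids}
\label{sec:basic}

For $c\in\V$ put $p_{c,s}=Q^{c\cap G}_s$. Then $\alpha_g\beta_h(p_{c,s})=p_{gcg^{-1},hs}$.

A {\it clique} is a set $\kappa$ of commuting elements of $\V$. An {\it atom} of $\kappa$ is a nonzero product $\prod_{c\in\kappa}p_{c,\phi(c)}$. The atoms of $\kappa$ form a partition. A {\it realization} of a list of cliques is a choice of one atom of each, no two of them orthogonal. It defines a map $\phi$ on the union of the cliques, with $p_{c,\phi(c)}p_{c',\phi(c')}\neq0$ for all $c,c'$.

We shall use the following observation freely. Given a realization of one or two cliques, we may enlarge the cliques, or add one more clique, and extend the realization. Indeed, if $qq'\neq0$, then $qq''q'\neq0$ for some member $q''$ of any given partition.

\begin{prop}
\label{prop:basic}
Let $\phi$ be a realization.

(a) Each $\phi(c)$ is a closed support of rank $1$. If $c$ is a bounding pair braid, then so is $\phi(c)$.

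(b) If $c\neq c'$ commute, then $\phi(c)\neq\phi(c')$, and the curves of each of these supports avoid the other. If $c$ and $c'$ are also parallel bounding pair braids, then so are their images.

(c) If $c$ and $c'$ do not commute and their images lie in $\W$, then the images do not commute.

(d) If one of the cliques contains all the braids $\gamma_i\gamma_j$ of a chain of at least three curves, then $\phi(\gamma_i\gamma_j)=\delta_i\delta_j$ for a chain of distinct curves $\delta_i$.
\end{prop}

\begin{proof}
Let $c\neq c'$ commute. By Proposition \ref{prop:active}(ii), a component of $R-\partial c$ is active or a pair of pants, unless it is the complement of the carrier of an $n$-string bounding pair braid, or of an $n$-string twist braid on the torus. No curve of $c'$ is interior to such a complement. So Proposition \ref{prop:strict} gives $p_{c,s}p_{c',s}=0$. With Proposition \ref{prop:commuting}, this proves the first sentence of (b).

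If the images in (c) commuted, they would generate an abelian group $L$. Proposition \ref{prop:free}, for $L\cap G$ acting on a point and $Q=1$, would give $p_{c,\phi(c)}p_{c',\phi(c')}=0$. This proves (c).

Call a clique $c_1,\dots,c_r$ {\it admissible} if each $c_j$ has a curve interior to an active component of $R-(\partial c_1\cup\dots\cup\partial c_{j-1})$. Let $A_j$ be generated by the $c_i\cap G$ with $i\leq j$. If $\prod_{j=0}^rQ^{A_j}_{s_j}\neq0$, then $s_0<s_1<\dots<s_r$, by Propositions \ref{prop:support}, \ref{prop:commuting} and \ref{prop:strict}. By Proposition \ref{prop:rank}, $s_j$ has rank $j$.

Every $c\in\V$ begins an admissible clique. For a full nonseparating chain $\gamma_0,\dots,\gamma_r$, listed in any order, take $c_j=\gamma_0\gamma_j$. For a $k$-string twist braid, take nested twist braids with $k,k-1,\dots,2$ strings, and continue in the previous way with a nonseparating chain of $r-k+2$ curves outside the disc. So each $\phi(c)$ has rank $1$.

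The three bounding pair braids of a nonseparating chain of three curves have powers in the group $A_2$ of an admissible clique. Adjoining their intersections with $G$ to the $A_j$, $j\geq2$, does not affect the argument above. So on any atom their three distinct images lie below a support of rank $2$. By Proposition \ref{prop:rank}(iv), they are the three braids of a chain of three curves. This completes (a).

In (d), $\phi$ is now an injection on the edges of a complete graph which sends triangles to triangles. The images of the edges at a vertex meet pairwise. No three of them form a triangle, by injectivity. So they have a common vertex, which gives (d). The rest of (b) follows by refining $p_{c,\phi(c)}p_{c',\phi(c')}$ to an atom of a full chain.
\end{proof}

\section{counting strings}
\label{sec:strings}

In this section we show that realizations preserve the kind of a braid and its number of strings. The first two propositions adapt arguments of \cite[Section 3]{ky2}. A {\it pentagon} is a cyclic sequence of five elements of $\W$ in which two different terms commute exactly when they are consecutive. It is a union of three cliques.

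\begin{prop}
\label{prop:pentagon}
If $r=2$, then no pentagon consists of pairwise parallel bounding pair braids.
\end{prop}

\begin{proof}
Let $d_1,\dots,d_5$ be such a pentagon. Consecutive terms share a curve, since a chain has at most three curves. Suppose that $d_1=\delta\delta'$, $d_2=\delta\eta$ and $d_5=\delta'\eta'$. Then $\eta$ crosses $\eta'$. The common curve of $d_3$ and $d_4$ crosses none of these four curves. So it belongs to both full chains $\{\delta,\delta',\eta\}$ and $\{\delta,\delta',\eta'\}$. If it is $\delta$, then $d_4$ commutes with $d_1$. If it is $\delta'$, then $d_3$ does. Both are impossible.

Hence all the terms share a curve: $d_i=\delta\eta_i$. Count the punctures between $\delta$ and $\eta_i$, with a sign recording the side of $\delta$, modulo $3$. The result is nonzero, and it differs for consecutive $i$. But a pentagon cannot be colored with two colors.
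\end{proof}

\begin{prop}
\label{prop:notparallel}
Let $\kappa$ be the clique of a nonseparating chain $\gamma_1,\dots,\gamma_r$. Let $c\in\V$ commute with $\kappa$. Suppose that $c$ is either a $2$-string twist braid, or a $1$-string bounding pair braid with a curve $\eta$ such that $\eta$ is not parallel to $\gamma_1$ and $\eta\cup\gamma_1$ does not separate $S$. Then on no atom of $\kappa\cup\{c\}$ is $\phi(c)$ a bounding pair braid parallel to those of $\phi(\kappa)$.
\end{prop}

\begin{proof}
Assume the contrary. Suppose first that $r\geq3$. A chain has at most $r+1$ curves, so some $\delta_j$ is a curve of $\phi(c)$. The curve $\gamma_j$ lies in an active component of the complement of $\partial c$ and the other $\gamma_i$. So this component contains a curve $\gamma'$ which is parallel to $\gamma_j$ and crosses it. Fix $i\neq j$, and extend $\phi$ to $c'=\gamma_i\gamma'$. By Proposition \ref{prop:basic}(b), $\phi(c')$ crosses neither $\partial\phi(c)$ nor any $\delta_l$ with $l\neq j$. So it commutes with $\phi(\gamma_i\gamma_j)$, contrary to Proposition \ref{prop:basic}(c).

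Suppose that $r=2$. Put $b=\gamma_1\gamma_2$ and $\gamma=\gamma_1$. We cut $R$ along $\gamma$, and along $\eta$ in the second case, and denote the new holes by $\gamma^\pm$, $\eta^\pm$. An embedded path through holes and punctures determines the curve surrounding it.

If $c$ is a twist braid with punctures $x,y$, choose a path $\gamma^+xy\gamma^-$ so that $xy$ determines the curve of $c$ and $\gamma^+xy$ determines $\gamma_2$. The subpaths
$$xy,\quad\gamma^+xy,\quad\gamma^+x,\quad y\gamma^-,\quad xy\gamma^-$$
give a pentagon, in which the last four curves are paired with $\gamma$.

In the second case, let $x$ and $y$ be the punctures of $b$ and $c$. Choose a path $\eta^-x\gamma^+y\eta^+$ whose arcs $x\gamma^+$ and $y\eta^+$ lie in the carriers of $b$ and $c$. The subpaths
$$x\gamma^+y,\quad x\gamma^+,\quad y\eta^+,\quad\eta^-x,\quad\gamma^+y$$
give a pentagon, in which each curve is paired with $\gamma$ or $\eta$.

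In either case $b$ and $c$ are consecutive terms. Extend $\phi$ to the pentagon. By Proposition \ref{prop:basic}, its image is a pentagon of pairwise parallel bounding pair braids. This contradicts Proposition \ref{prop:pentagon}.
\end{proof}

Let $\kappa$ now be the clique of a full nonseparating chain $\gamma_0,\dots,\gamma_r$, listed in order. Let $x_i$ be the puncture between $\gamma_{i-1}$ and $\gamma_i$, with indices modulo $n$ on the torus.

\begin{prop}
\label{prop:order}
On every atom of $\kappa$, the curves $\delta_{i-1}$ and $\delta_i$ bound an annulus with a single puncture $x_i'$. Every realization sends $2$-string twist braids to $2$-string twist braids.
\end{prop}

\begin{proof}
Suppose that the genus is at least $2$. Given $c=\gamma_{i-1}\gamma_i$, choose outside its carrier a chain of $n$ curves as in Proposition \ref{prop:notparallel}. The image chain encloses at least $n-1$ punctures, and these lie outside the carrier of $\phi(c)$. This proves the first assertion in this case.

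In any genus, a $2$-string twist braid $t$ lies between $\gamma_{i-1}$ and $\gamma_{i+1}$ for some full chain. Extend a given value $\phi(t)$ first over the braids of $\kappa$ not involving $\gamma_i$, and then to $\kappa$. The curves $\delta_j$, $j\neq i$, avoid $\phi(t)$. Every puncture lies in an annulus between them. One of these annuli has two punctures, and the others have one. By Proposition \ref{prop:rank}(iii), $\phi(t)\in\W$. A bounding pair braid disjoint from these curves is parallel to them, so Proposition \ref{prop:notparallel} shows that $\phi(t)$ is a twist braid. Its punctures are the two next to $\delta_i$.

Suppose that $S$ is a torus and that $\gamma_i,\gamma_j$ are not consecutive. Then two such twist braids, across $\gamma_i$ and across $\gamma_j$, commute. Their images have no common puncture, so $\delta_i,\delta_j$ are not consecutive. The first assertion follows by counting.
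\end{proof}

\begin{prop}
\label{prop:twist}
Let $t$ be a twist braid whose carrier is a thin neighborhood of an arc through $x_1,\dots,x_k$, crossing each of $\gamma_1,\dots,\gamma_{k-1}$ once and no other $\gamma_i$. In every realization of $\kappa$ and $\{t\}$, the image $\phi(t)$ is a twist braid with punctures $x'_1,\dots,x'_k$.
\end{prop}

\begin{proof}
The subarcs from $x_i$ to $x_{i+1}$ give $2$-string twist braids $t_i$ commuting with $t$. Add those with $i$ odd to the clique $\{t\}$, and take those with $i$ even as a third clique. By Propositions \ref{prop:order} and \ref{prop:basic}(b), $\phi(t_i)$ is a twist braid with punctures $x_i',x'_{i+1}$. Its curve avoids $\phi(t)$.

Suppose that $k\leq r$. The curves $\delta_0,\delta_k,\dots,\delta_r$ avoid $\phi(t)$, so $\phi(t)\in\W$ as before. If it were a bounding pair braid, it would be parallel to these curves. By injectivity it would have a curve interior to the annulus $Z$ containing $x_1',\dots,x_k'$. This curve would separate those punctures in $Z$, and so would cross some $\partial\phi(t_i)$. Hence $\phi(t)$ is a twist braid carried in $Z$.

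Suppose that $S$ is a torus and $k=n$. A surface $Y$ as in Proposition \ref{prop:rank}(iii) is $R$ or the complement of one nonseparating curve, so it contains $\partial\phi(t_1)$. A bounding pair separates the punctures. So again $\phi(t)$ is a twist braid.

In both cases, if the carrier of $\phi(t)$ contains one of $x'_i,x'_{i+1}$, then it contains the other.
\end{proof}

Every twist braid has this position for some full chain. So for each $c\in\V$ the projections $p_{c,d}$, $d\in\W$, form a partition.

\section{detecting punctures}
\label{sec:punctures}

Let $\V_x$ be the set of $1$-string bounding pair braids in $\V$ with puncture $x$. Call two of them {\it neighbors} if both carriers lie outside a common subsurface of genus one less than that of $S$, with one boundary circle, which contains the other $n-1$ punctures.

\begin{prop}
\label{prop:connected}
Any two elements of $\V_x$ are joined by a sequence of neighbors.
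\end{prop}

\begin{proof}
We use Putman's method \cite{pu}. The standard generators of $PMod_R$ are twists about a family of curves which contains $\partial a$ for some $a\in\V_x$, and in which only one curve $\eta$ crosses the carrier of $a$, and does so once (\cite[Section 4.4.4]{fm}, \cite{lp}). The twist about $\eta$ and its inverse move $a$ to neighbors of $a$. The other generators fix $a$. Since $PMod_R$ is transitive on $\V_x$, the result follows.
\end{proof}

\begin{prop}
\label{prop:punctures}
There is a partition $(\varepsilon_\pi)$, indexed by the permutations of the punctures, which is fixed by $\alpha$ and $\beta$ and commutes with all $p_{c,d}$. If $\varepsilon_\pi p_{c,d}\neq0$ and $c$ has a carrier with set of punctures $I$, then $d$ is of the same kind as $c$ and has a carrier with set of punctures $\pi(I)$.
\end{prop}

\begin{proof}
Let $a,a'\in\V_x$ be neighbors, and let $p_{a,d}p_{a',d'}\neq0$. Their common subsurface carries a braid $c\in\V$ which is an $(n-1)$-string twist braid if $n\geq3$, and a $1$-string bounding pair braid if $n=2$. Extend the realization to $c$. By Section \ref{sec:strings}, $d$ and $d'$ are $1$-string braids at the one puncture outside the carrier of $\phi(c)$.

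Two partitions with the same index set coincide if members with different indices are orthogonal. So, by Proposition \ref{prop:connected}, the sum $\varepsilon_{x,x'}$ of the $p_{a,d}$ over all $1$-string $d$ with puncture $x'$ does not depend on $a\in\V_x$. It is therefore fixed by $\alpha$ and $\beta$. By Corollary \ref{cor:z}(ii) it commutes with every $p_{c,d}$. Put $\varepsilon_\pi=\prod_x\varepsilon_{x,\pi(x)}$. For any full nonseparating chain, $\varepsilon_\pi$ is the sum of the atoms on which $x_i'=\pi(x_i)$ for all $i$. Now apply Propositions \ref{prop:order} and \ref{prop:twist}.
\end{proof}

\section{preservation of surface subgroups}
\label{sec:surfsubgp}

Let $\PP_c$ be the abelian von Neumann algebra generated by the $p_{c,d}$, $d\in\W$. Let $\B$ be generated by the $\PP_a$ for all $1$-string bounding pair braids $a\in\V$. Let $\B'$ be its commutant in $\M$. For a permutation $\pi$, a puncture $y$ and a cyclic subgroup $\xi$ of $P/F_{\pi(y)}$, put
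$$\bar p^{\,\pi,y}_{c,\xi}=\sum_{ext_{\pi(y)}(d)=\xi}\varepsilon_\pi p_{c,d}.$$

\begin{prop}
\label{prop:invariant}
Let $c\in\V$ be small, and let $y$ lie outside its carrier $Z$. Then $\bar p^{\,\pi,y}_{c,\xi}$ is fixed by $\alpha(F_y\cap G)$.
\end{prop}

\begin{proof}
Let $c^+$ be a braid of the same kind as $c$, with a carrier which contains $Z$ and has $y$ as its only additional puncture. Suppose that $\varepsilon_\pi p_{c,d}p_{c^+,d^+}\neq0$. Then $d$ and $d^+$ commute. By Proposition \ref{prop:punctures}, the carrier of $d$ lies in a carrier of $d^+$ of the same kind, whose only additional puncture is $\pi(y)$. So $ext_{\pi(y)}(d)=ext_{\pi(y)}(d^+)$. Hence $\bar p^{\,\pi,y}_{c,\xi}=\bar p^{\,\pi,y}_{c^+,\xi}$.

Let $g\in F_y\cap G$. Write $g^{-1}$ as the end of an isotopy $H_t$ of $S$ which starts at the identity and fixes the punctures other than $y$. Let $Z^+$ be a slight enlargement of $Z$. While $H_t(y)\notin Z$, the surface $H_t^{-1}(Z)$ carries a locally constant small braid. While $H_t(y)$ is interior to $Z^+$, the surface $H_t^{-1}(Z^+)$ carries a locally constant braid. These two open sets of times cover $[0,1]$, and on their intersection the two braids are related as $c$ and $c^+$ were. Therefore $\bar p^{\,\pi,y}_{c,\xi}=\bar p^{\,\pi,y}_{gcg^{-1},\xi}$.
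\end{proof}

\begin{prop}
\label{prop:central}
The projections of Proposition \ref{prop:invariant} lie in $\B'$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:z}(ii), they commute with $\PP_{c'}$ whenever $c'\subset F_y$. This covers the elements of $\V_y$. Let $a=\gamma_0\gamma_1\in\V_x$, where $x\neq y$. Choose $\gamma_2$ so that $a'=\gamma_1\gamma_2\in\V_y$ and $b=\gamma_0\gamma_2$ has a carrier with punctures $x,y$. Let $t$ be a twist braid in this carrier. Both $a'$ and $t$ lie in $F_y$, so it suffices to show that $\PP_a\subset\PP_t\vee\PP_{a'}$.

If $p_{t,d'}p_{b,d}p_{a',d''}\neq0$, then $d'$ and $d''$ are carried in the same twice-punctured carrier of $d$. This carrier is filled by $\partial d'$ and the curve of $d''$ which crosses it. So $d'$ and $d''$ determine $d$. Since $p_{b,d}$ commutes with $\PP_t$ and $\PP_{a'}$, it is the iterated sum of the products $p_{t,d'}p_{a',d''}$ over the pairs which determine $d$. Thus $\PP_b\subset\PP_t\vee\PP_{a'}$. Finally, $\PP_a\subset\PP_b\vee\PP_{a'}$ by Proposition \ref{prop:basic}(d).
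\end{proof}

\begin{prop}
\label{prop:abelian}
All the projections $p_{c,d}$ commute.
\end{prop}

\begin{proof}
Let $c,c'\in\V$ be distinct commuting small braids. Let $y$ be a puncture of $c$ and $x$ a puncture of $c'$. Fix $\pi$, and fix $d$ with $\varepsilon_\pi p_{c,d}\neq0$. We claim that $ext_{\pi(y)}$ is injective on the set of $d'$ with $\varepsilon_\pi p_{c,d}p_{c',d'}\neq0$. If two of them have the same image, then suitable generators of them differ by an element $h\in F_{\pi(x)}\cap F_{\pi(y)}$ which commutes with $d$. Since $d$ lies in the free group $F_{\pi(y)}$, a nonzero power of $h$ lies in $d$. But $d\cap F_{\pi(x)}=1$. So $h=1$, as claimed.

It follows that each nonzero $\varepsilon_\pi p_{c,d}p_{c',d'}$ equals $p_{c,d}\,\bar p^{\,\pi,y}_{c',\xi}$, where $\xi=ext_{\pi(y)}(d')$. By Proposition \ref{prop:central}, $\PP_{c'}\subset\PP_c\vee\B'$. By symmetry, $\PP_c\vee\B'=\PP_{c'}\vee\B'$.

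Two neighbors commute with a small braid of $\V$ in their common subsurface. Each element of $\V_x$ commutes with an element of $\V_y$. So, by Proposition \ref{prop:connected}, the algebra $\PP_a\vee\B'$ is the same for all $1$-string bounding pair braids $a\in\V$. It contains $\B$, and each $\PP_a$ is central in it. Hence $\B$ is abelian.

By Proposition \ref{prop:basic}(d), $\B$ contains $\PP_b$ for every bounding pair braid $b\in\V$. Take a full nonseparating chain, with clique $\kappa$, and such a $b$ commuting with no member of $\kappa$. The joint atoms of $\kappa$ and $b$ form a partition in $\B$. By Proposition \ref{prop:basic}, it is indexed by pairs consisting of an indexed full chain and a bounding pair crossing all but at most one of its curves. The group $G$ acts freely on these pairs. Indeed, the stabilizer of a full chain consists of multitwists whose exponents sum to zero, and a multitwist fixing a curve has exponent zero on every curve which that curve crosses. So $\B$ contains a fundamental domain for $\beta$. By Corollary \ref{cor:z}(iii), it contains all $p_{c,d}$.
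\end{proof}

\section{the main results}
\label{sec:main}

\begin{thm}
\label{thm:taut}
Let $\Gamma$ and $\Gamma'$ be as in Theorem 1, and let $\M$ be a coupling from $\Gamma$ to $\Gamma'$. There is a unique partition $(E_m)$ in $\M$, indexed by $Mod^*_R$, such that $\alpha_g\beta_h(E_m)=E_{hmg^{-1}}$ for all $g\in\Gamma$ and $h\in\Gamma'$.
\end{thm}

\begin{proof}
Choose $G\subset\Gamma\cap\Gamma'$ as in Section \ref{sec:prelim}. Then $\M$ is a coupling from $G$ to $G$. By Proposition \ref{prop:abelian}, the $p_{c,d}$ are characteristic functions on a measure space. By Proposition \ref{prop:basic}, almost every point defines a map $\V\to\W$ as in Theorem \ref{thm:ky}. This map is induced by a unique mapping class. So the projections $E_m=\prod_cp_{c,mcm^{-1}}$ form a $G\times G$-equivariant partition. It is unique by Proposition \ref{prop:unique}. For $(g,h)\in\Gamma\times\Gamma'$, the partition $m\mapsto\alpha_g\beta_h(E_{h^{-1}mg})$ is also $G\times G$-equivariant, so it equals $(E_m)$.
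\end{proof}

An injective homomorphism $\delta:\Gamma\to\Gamma'$ makes $\ell^\infty\Gamma'$ into a coupling. The identity element lies under some $E_m$, and then $\delta(g)=mgm^{-1}$. In this way Theorem \ref{thm:taut} contains the theorems of \cite{iim} and the group-theoretic results of \cite{ky1}, \cite{ky2} quoted in the introduction.

\begin{proof}[Proof of Theorem 1]
By (\ref{eq:icc}), $L(\Gamma)$ and $L(\Gamma')$ are $\mathrm{II}_1$ factors. The map $\theta$ defines an $L(\Gamma)$-$L(\Gamma')$-bimodule $\HH$ of right dimension $t$. Let $\mathcal R$ be the hyperfinite $\mathrm{II}_1$ factor, and let both groups act by conjugation on $\M=B(\HH)\ot\mathcal R$. This algebra is the commutant of $\mathcal R^{op}$ on $\HH\otimes L^2(\mathcal R)$. Modules over a $\mathrm{II}_1$ factor are classified by dimension. So, over $L(\Gamma)\ot\mathcal R^{op}$, this space has the form $\ell^2\Gamma\otimes\mathcal K$, and the projection onto $\delta_1\otimes\mathcal K$ is a fundamental domain for $\Gamma$. In the same way $\Gamma'$ has a fundamental domain $e$, of trace $t$.

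Let $(E_m)$ be given by Theorem \ref{thm:taut}. By uniqueness it commutes with the unitaries of $\mathcal R$, so it lies in $B(\HH)$. Summing over cosets gives
\begin{equation}
\label{eq:dim}
t=\sum_m\Tr(eE_m)=\sum_{\Gamma'm}\dim E_m\HH.
\end{equation}
So $t$ is an integer.

Let $t=1$, so that $\HH=L^2(L(\Gamma'))$. The nonzero $E_m$ are indexed by one coset $\Gamma'm$. This coset is invariant under right multiplication by $\Gamma$, so $m\Gamma m^{-1}\subset\Gamma'$. The range of $E_m$ is spanned by a unit vector $w$. The vectors $wu_h^*$, $h\in\Gamma'$, are orthonormal, so $w$ is a unitary. Since $(g,mgm^{-1})$ fixes $E_m$, we have $\theta(u_g)wu^*_{mgm^{-1}}=\chi(g)w$ for a character $\chi$.

Finally, conjugation by $m$ preserves $P$, and hence the ratio of $[\Gamma:\Gamma\cap P]$ to $[P:\Gamma\cap P]$. So $m\Gamma m^{-1}\subset\Gamma$ forces equality.
\end{proof}

\begin{cor}
The fundamental group of $L(\Gamma)$ is trivial, and
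$$\mathrm{Out}(L(\Gamma))\cong\mathrm{Hom}(\Gamma,\mathbb T)\rtimes(N(\Gamma)/\Gamma),$$
where $N(\Gamma)$ is the normalizer in $Mod^*_R$.
\end{cor}

\begin{proof}
If $L(\Gamma)\cong L(\Gamma)^t$, then $t$ and $1/t$ are integers. Suppose that $u_g\mapsto\chi(g)u_{mgm^{-1}}$ is conjugation by a unitary. The absolute values of its Fourier coefficients are invariant under $h\mapsto mgm^{-1}hg^{-1}$. By (\ref{eq:icc}) they vanish for $h\neq m$. So $m\in\Gamma$ and $\chi=1$. The rest is Theorem 1.
\end{proof}

Theorem 2 will follow from the next proposition, a noncommutative form of Furman's construction \cite{f}.

\begin{prop}
\label{prop:furman}
Let $\M$ be a von Neumann equivalence from $\Gamma$ to $\Lambda$. There are a homomorphism $\rho:\Lambda\to Mod^*_R$ and a partition $(E_m)$ in $\M$ such that $\alpha_g\beta_l(E_m)=E_{gm\rho(l)^{-1}}$. Each $E_m$ commutes with the unitaries of $\M^{\Gamma\times\Lambda}$.
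\end{prop}

\begin{proof}
Let $f$ and $e$ be fundamental domains for $\Gamma$ and $\Lambda$. Let $\Lambda$ act diagonally on tensor powers of $\M$. Then $(\M\ot\M)^\Lambda$, with the trace $\Tr_\Lambda$, is a coupling from $\Gamma$ to $\Gamma$. Indeed, $\sum_l\beta_l(f)\otimes\beta_l(e)$ and its flip are fundamental domains of trace $\Tr(f)\Tr(e)$. Let $(J_m)$ be the partition given by Theorem \ref{thm:taut}. By uniqueness, the flip sends $J_m$ to $J_{m^{-1}}$, and $J_m$ commutes with $w\otimes1$ for each unitary $w\in\M^{\Gamma\times\Lambda}$.

Write $J^{ij}_m$ for $J_m$ placed in the factors $i,j$ of $(\M\ot\M\ot\M)^\Lambda$. Put $p=J^{12}_m$, $q=J^{23}_k$ and $q'=J^{13}_{km}$. Since $\sum_{g\in\Gamma}J_{mg}\leq1$, we have $(\Tr\otimes\mathrm{id})(J_m)\leq\Tr(f)$. So $\|pq\|_2^2\leq\Tr(f)\Tr_\Lambda(J_k)$ is finite. The function $j\mapsto\|J^{13}_{kmj}\,pq\|_2^2$ is therefore summable. It is invariant under $G$-conjugation, as we see by applying $(g,mgm^{-1},kmg(km)^{-1})$. By (\ref{eq:icc}), $pq=q'pq$. Permuting the factors gives $q'p=qq'p$ in the same way. Hence $pq=qq'pq=qpq$. So $p$ and $q$ commute, and
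\begin{equation}
\label{eq:cocycle}
J^{12}_mJ^{23}_k\leq J^{13}_{km}.
\end{equation}

Let $\mathcal C\subset\M$ be generated by the slices $(\varphi\otimes\mathrm{id})(J_m)$, $\varphi\in\M_*$. By flip symmetry it is also generated by the slices $(\mathrm{id}\otimes\varphi)(J_m)$. Since $J^{12}$ commutes with $J^{23}$, the algebra $\mathcal C$ is abelian, and $J_m\in\mathcal C\ot\mathcal C$. Write $\mathcal C=L^\infty(X)$, and regard $J$ as a map $X\times X\to Mod^*_R$. By (\ref{eq:cocycle}) and Fubini's theorem, $J(x,y)=\psi(y)\psi(x)^{-1}$ almost everywhere, for a measurable map $\psi$. Let $E_m$ be the characteristic function of $\psi^{-1}(m)$. Then $J_k=\sum_mE_m\otimes E_{km}$.

So the nonzero $E_m$ are the minimal projections of the invariant algebra $\mathcal C$, and both groups permute them. The equivariance of $J$ shows that $\alpha_g(E_m)=E_{gm}$. Its $\Lambda$-invariance shows that each $l\in\Lambda$ acts on the indices by a right translation. This defines $\rho$.
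\end{proof}

\begin{proof}[Proof of Theorem 2]
(i) Let $E_m\neq0$ be as in Proposition \ref{prop:furman}. As in (\ref{eq:dim}), the traces of the $E_k$, summed over the cosets $\Gamma k$, give $\Tr(f)$. Summed over the cosets $k\rho(\Lambda)$, they give $|\ker\rho|\Tr(e)$. The kernel is finite, because it fixes the projection $E_m$ of finite trace $\sum_l\Tr(\beta_l(e)E_m)$. The trace of $E_k$ is constant on $\Gamma m\rho(\Lambda)$. So this double coset is a finite union of cosets on each side. Hence $m\rho(\Lambda)m^{-1}$ is commensurable with $\Gamma$, and $\rho(\Lambda)$ is commensurable with $P$.

(ii) Now $\theta$ defines a bimodule $\HH$ of left dimension $1/t$ and right dimension $t$. As in the proof of Theorem 1, $B(\HH)\ot\mathcal R$ is a von Neumann equivalence. The partition of Proposition \ref{prop:furman} lies in $B(\HH)$. Since $L(\Lambda)$ is a factor, $\Lambda$ has no nontrivial finite normal subgroup, so $\rho$ is injective. The two sums in (i) show that $1/t$ and $t$ are integers. So $t=1$, and the nonzero $E_k$ have rank one and are indexed by a single coset $\Gamma m=m\rho(\Lambda)$. As before, the range of $E_m$ is spanned by a unitary $w$. Put $\delta(g)=\rho^{-1}(m^{-1}gm)$. Since $(g,\delta(g))$ fixes $E_m$, we obtain $\theta(u_g)=\chi(g)wu_{\delta(g)}w^*$.
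\end{proof}

\end{document}
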